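# A Short Proof of the Ergodic Hypothesis for Hard Ball Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof that $N\ge2$ elastic hard balls on a flat torus of dimension $\nu\ge3$ form an ergodic, completely hyperbolic, Bernoulli system. It covers all masses, and all but countably many of the torus sizes for which the interior of the configuration space is connected. Like the earlier proofs, it verifies the hypotheses of the Theorem on Local Ergodicity. Here the verification consists of a dimension count for a self-adjoint operator and an averaging argument. It needs neither a complexification of the dynamics nor an induction on $N$.

Primary subject classification: 37D50

## §1. Introduction

The Boltzmann–Sinai hypothesis says that a gas of hard balls on a torus is ergodic once its trivial integrals are fixed. Sinai proved it for two disks [Sin(1970)]. Sinai and Chernov treated two balls in any dimension and established the Theorem on Local Ergodicity [S-Ch(1987)], later refined in [K-S-Sz(1990)] and [B-Ch-Sz-T(2002)]. Krámli, Simányi and Szász settled three balls, and four balls for $\nu\ge3$ [K-S-Sz(1991)], [K-S-Sz(1992)]. Simányi then settled the case $N\le\nu$ [Sim(1992)].

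For arbitrary $N$ there are two routes. The first complexifies the dynamics, regards the masses as variables, and removes a ball by setting its mass to zero. It gave hyperbolicity [S-Sz(1999)] and then, for $\nu\ge3$, ergodicity [Sim(2004)] for almost all parameters. The planar counterpart is [Sim(2003)]. The second route has no exceptional masses. It combines the hyperbolicity theorem of [Sim(2002)], measure estimates near a hypothetical separating hypersurface [Sim(2009)], and a separate proof of the Chernov–Sinai Ansatz [Sim(2013)]. Both routes are inductions on $N$. Our purpose is to reprove the theorem of [Sim(2004)] by a shorter argument that uses neither.

Take $N$ balls of radius $r$ and masses $m_i>0$ in $\mathbb T^\nu=\mathbb R^\nu/L\mathbb Z^\nu$. Their non-overlapping configurations, modulo common translations, form the configuration space $\mathbf Q$. Its tangent space is
$$
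\mathcal Z=\Big\{(v_1,\dots,v_N)\in(\mathbb R^\nu)^N:\ \sum m_iv_i=0\Big\},\qquad \langle V,V'\rangle=\sum m_i\langle v_i,v_i'\rangle ,
$$
of dimension $d=\nu(N-1)$. Free motion with elastic collisions is a semi-dispersing billiard flow $\{S^t\}$ on the unit tangent bundle $\mathbf M$ of $\mathbf Q$. It preserves the Liouville measure $\mu$.

The customary strategy has three steps; the terms are defined in §2.

**Step I.** Orbits with enough collisions are sufficient, apart from a set of codimension two.

**Step II.** The orbits without enough collisions form a slim set.

**Step III.** Almost every orbit leaving a singularity is sufficient.

We prove Step I directly. We prove Step II in a form that, together with Step I, immediately gives Step III. The result is the following.

**Theorem.** *Fix $N\ge2$, $\nu\ge3$ and $r>0$. Suppose that $\operatorname{int}\mathbf Q$ is connected and that $L$ lies outside the countable set of §2.1. Then, for all positive masses $m_1,\dots,m_N$, the flow $(\mathbf M,\{S^t\},\mu)$ is ergodic, completely hyperbolic, and Bernoulli.*

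**Remark 1.** The excluded parameters $(m_1,\dots,m_N;L)$ have measure zero, so this contains the theorem of [Sim(2004)]. The statement for all masses is known from [Sim(2013)]; our contribution is the proof. We quote only the general billiard theory listed in §2 and the classical case $N=2$. The earlier proofs rely on these too.

**Remark 2.** Several ingredients have precedents. Comparing true velocity histories with freely chosen ones is an idea of [S-Sz(2000)] and [Sim(2002)], and our space $\mathcal A$ is its linearization. The forms $H$ and $\Omega$ of §3 are modeled on the index form of a geodesic and on the second variation along an abnormal extremal in control theory. The relative motion of two non-interacting groups of balls is exploited in [Sim(1992)], and a non-inductive, measure-zero version of Step II is Theorem 5.1 of [S-Sz(1999)]. The virial inequality of §4 adapts a classical device for balls in the whole space, see [I(1989)].

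Section 2 collects the prerequisites. Steps I and II occupy §3 and §4, and §5 completes the proof.

## §2. Prerequisites

It is convenient not to fix the energy, so we mostly work in
$$\widehat{\mathbf M}=\operatorname{int}\mathbf Q\times(\mathcal Z\setminus\{0\}).$$
Multiplying the velocity by a positive number only rescales time.

### 2.1. The excluded values of $L$

The walls of $\mathbf Q$ are level sets of the functions $|q_i-q_j-La|$, $a\in\mathbb Z^\nu$. We exclude $L$ if, at some configuration of at most $N$ balls, a convex combination of the differentials of those functions that equal $2r$ vanishes. For every other $L$, the table $\mathbf Q$ and the tables of all subsystems subtend a uniformly positive solid angle at their boundary points. Collisions then do not accumulate in finite time [B-F-K(1998)].

Only countably many values are excluded. Indeed, rescale to $L=1$ and fix a finite family of these functions. The set where they have a common positive value and a convex combination of their differentials vanishes is semialgebraic. The common value has zero derivative along every smooth curve in this set, so it takes only finitely many values there.

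### 2.2. Singularities

A collision is *singular* if it is tangential or simultaneous with another one. If $S^{[0,T]}x$ is non-singular, then $S^T$ is a real-analytic diffeomorphism near $x$. (Endpoints of segments are never collision times.) We use the following standard facts; see [K-S-Sz(1990), §4] and [K-S-Sz(1991), Lemma 4.15].

- Singular orbits have measure zero.
- The set $\mathbf D\subset\widehat{\mathbf M}$ of points whose orbit has more than one singularity is covered by countably many submanifolds of codimension at least two. Lying on several singularity manifolds at once counts as more than one singularity.
- An orbit with exactly one singularity has two *branches*. They are the possible limits of nearby non-singular orbits.

### 2.3. Neutral vectors and sufficiency

Consider a non-singular segment $S^{[0,T]}x$ with collisions $\sigma_1,\dots,\sigma_n$ at times $t_1<\dots<t_n$. Each $\sigma_k$ is a pair of labels, and these pairs are the edges of the *collision graph* on $\{1,\dots,N\}$. The base space of $\sigma_k=\{i,j\}$ is
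$$\mathcal L_k=\{W\in\mathcal Z:\ w_h=0\text{ for }h\ne i,j\}.$$
The orthogonal projection $\pi_k$ onto $\mathcal L_k$ has kernel $\{w_i=w_j\}$. The successive velocities satisfy $V_k=R_kV_{k-1}$, where $R_k$ is the reflection along the unit normal $\mathbf n_k\in\mathcal L_k$ of the wall. Put $U_k=R_k\cdots R_1$, $U_0=\mathrm{Id}$, and
$$E_k=U_{k-1}^{-1}(\mathcal L_k\cap V_{k-1}^\perp)=U_k^{-1}(\mathcal L_k\cap V_k^\perp).$$

A vector $W\in\mathcal Z$ is *neutral* if the vectors $W_k=U_kW$ satisfy
$$\pi_kW_{k-1}=\alpha_k\,\pi_kV_{k-1}\qquad(1\le k\le n)\tag{2.1}$$
for some numbers $\alpha_k$, the *advances*. An equivalent condition is $\pi_kW_k=\alpha_k\pi_kV_k$. These are the directions in which the initial configuration can be translated without changing the velocities. They form the *neutral space*
$$\mathcal N=(E_1+\dots+E_n)^\perp\ni V_0.$$

The segment is *sufficient* if $\dim\mathcal N=1$. This property is preserved by time reversal and by extending the segment. An orbit or semi-orbit is sufficient if it contains a sufficient segment. For an orbit with one singularity, this is required of both branches.

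The derivative of the flow acts at a collision by the standard formulas
$$\delta q^+=R\,\delta q^-,\qquad \delta V^+=R\Big(\delta V^-+\frac{2|\langle \mathbf n,V^-\rangle|}{\varrho}\,\Gamma^*\Gamma\,\delta q^-\Big).$$
Here $\varrho$ is the radius of the cylindrical wall, and
$$\Gamma y=\pi y-\frac{\langle\mathbf n,y\rangle}{\langle\mathbf n,V^-\rangle}\,\pi V^-,\qquad \ker\Gamma=\{y:\pi y\in\mathbb R\,\pi V^-\}.$$
Set $y_k=U_{k-1}^{-1}\delta q(t_k-0)$, $\eta_k=U_k^{-1}\delta V_k$ and $\tau_k=t_{k+1}-t_k>0$. The tangent space of $\widehat{\mathbf M}$ at $x$ is then identified with the $2d$-dimensional space of solutions of
$$y_{k+1}-y_k=\tau_k\eta_k\quad(1\le k<n),\qquad \eta_k-\eta_{k-1}=K_ky_k\quad(1\le k\le n),\tag{2.2}$$
where $K_k$ is symmetric and positive semidefinite with range $E_k$. We write $K_k^{-1}$ for its inverse on $E_k$.

### 2.4. Slim and negligible sets

A subset of a manifold is *slim* if it is covered by countably many closed null sets of topological codimension at least two. Slimness is a local property. We need two facts from dimension theory; see [E(1978), §1.8] and [K-S-Sz(1991), §2].

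- The complement of a slim set in a connected manifold is connected.
- A closed null set $A$ is slim if every point has arbitrarily small open neighborhoods $O$ with $O\setminus A$ connected.

We call a set *negligible* if it is slim and meets every real-analytic hypersurface in a set of hypersurface measure zero. Submanifolds of codimension at least two are negligible. So are subsets and countable unions of negligible sets, and their preimages under analytic local diffeomorphisms.

### 2.5. The Theorem on Local Ergodicity

Let $\mathcal{SR}^+\subset\partial\mathbf M$ be the $(2d-3)$-dimensional set of singular collisions, taken with their outgoing velocities. The *Chernov–Sinai Ansatz* requires that almost every point of $\mathcal{SR}^+$ have no other singularity on its orbit and have a sufficient forward orbit.

**Theorem on Local Ergodicity** ([S-Ch(1987)], [K-S-Sz(1990)], [B-Ch-Sz-T(2002), Theorems 4.4, 5.7, 5.13]). *Consider a semi-dispersing billiard with algebraic walls whose table has connected interior and satisfies the angle condition of §2.1. Assume the Ansatz. Then every sufficient interior phase point with at most one singularity on its orbit has a neighborhood contained, modulo a null set, in one ergodic component.*

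Two further general results apply to these billiards. If almost every point is sufficient, the flow is completely hyperbolic [S-Ch(1987)]. If it is also ergodic, it is K-mixing and Bernoulli [K-S(1986)], [C-H(1996)], [O-W(1998)].

## §3. Two Independent Conditions for Non-sufficiency

We shall show that a perturbation preserving a non-trivial neutral vector must satisfy two independent linear conditions. The first lemma, which is pure linear algebra, counts these conditions.

Fix the data $E_k,K_k,\tau_k$ of (2.2) and real numbers $\alpha_1,\dots,\alpha_n$. Put $E=E_1+\dots+E_n$. For a sequence $\theta=(\theta_0,\dots,\theta_n)$ in $\mathcal Z$, write $\Delta\theta_k=\theta_k-\theta_{k-1}$ for its jump at $k$. Define
$$\mathcal A=\{\theta:\ \Delta\theta_k\in E_k\text{ for }1\le k\le n\},\qquad \mathcal U=\{\theta\in\mathcal A:\ \theta_0=\theta_n=0\},$$
$$\Omega(\eta,\theta)=\sum_{k=1}^{n-1}(\alpha_{k+1}-\alpha_k)\langle\eta_k,\theta_k\rangle .$$
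Call two indices $l<k$ *linked* if $\alpha_l\ne\alpha_k$ and $E_l\not\perp E_k$. A *block* is an interval of indices. It is *spanning* if its spaces $E_k$ span $E$.

**Lemma 3.1.** *Suppose that $\{1,\dots,n\}$ is divided into four consecutive blocks. Assume that the first and the fourth each contain a linked pair, and that the second and the third are spanning. Then the condition*
$$\Omega(\eta,\theta)=0\quad\text{for all }\theta\in\mathcal U\tag{3.1}$$
*defines a subspace of codimension at least two in the space of solutions $(y,\eta)$ of (2.2).*

**Proof.** Give $\mathcal A$ the inner product
$$H(\eta,\theta)=\sum_{k=1}^{n-1}\tau_k\langle\eta_k,\theta_k\rangle+\sum_{k=1}^n\langle K_k^{-1}\Delta\eta_k,\Delta\theta_k\rangle .$$
Orthogonality in $\mathcal A$ will refer to $H$. Let $G$ be the self-adjoint operator with $H(G\eta,\theta)=\Omega(\eta,\theta)$, and put $\mathcal R=G\,\mathcal U$. A self-adjoint operator is injective on its range, so $G$ is injective on $\mathcal R$.

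*1. Reformulation.* Let $\mathcal J\subset\mathcal A$ consist of the $\eta$-parts of the solutions of (2.2). For a solution, summation by parts gives
$$H(\eta,\theta)=\langle y_n,\theta_n\rangle-\langle y_1,\theta_0\rangle\qquad(\theta\in\mathcal A).$$
Hence $\mathcal J\subset\mathcal U^\perp$. A solution has $\eta=0$ exactly when $y$ is a constant in $E^\perp$, so $\dim\mathcal J=d+\dim E$. This is also the dimension of the space of endpoint pairs $(\theta_0,\theta_n)$, which is the codimension of $\mathcal U$. Thus $\mathcal J=\mathcal U^\perp$.

Condition (3.1) says that $\eta\perp\mathcal R$. The codimension to be estimated is therefore
$$\kappa=\dim\mathcal U^\perp-\dim(\mathcal U+\mathcal R)^\perp=\dim\mathcal R-\dim(\mathcal R\cap\mathcal U).$$

*2. The operator $G$ shrinks supports.* Put
$$\mathcal A_a^-=\{\theta\in\mathcal A:\theta_k=0\text{ for }k\ge a\},\qquad \mathcal A_b^+=\{\theta\in\mathcal A:\theta_k=0\text{ for }k<b\},$$
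$$\mathcal R_{a,b}=\mathcal R\cap(\mathcal A_a^-+\mathcal A_b^+)^\perp .$$
Note that $\mathcal A_0^-=\mathcal A_{n+1}^+=0$. Since $\Omega$ vanishes on pairs of sequences with disjoint supports,
$$G\mathcal A_a^+\perp\mathcal A_a^-,\qquad G\mathcal A_a^-\perp\mathcal A_a^+.\tag{3.2}$$

Let $\eta\in\mathcal R_{a,b}\cap\mathcal U$. We claim that $\eta\in\mathcal A_{a+1}^+$. Otherwise its first non-zero term $\eta_k$ has $1\le k\le a$, and $\eta_k=\Delta\eta_k\in E_k$. Define $\theta_j=\eta_k$ for $j<k$ and $\theta_j=0$ for $j\ge k$. Then $\theta\in\mathcal A_a^-$, but
$$H(\eta,\theta)=-\langle K_k^{-1}\eta_k,\eta_k\rangle\ne0,$$
a contradiction. The same argument at the last non-zero term gives $\eta\in\mathcal A_{b-1}^-$.

By (3.2), it follows that $G$ maps $\mathcal R_{a,b}\cap\mathcal U$ injectively into $\mathcal R_{a+1,b-1}$. Consequently
$$\kappa\ \ge\ \dim\mathcal R_{a,b}-\dim(\mathcal R_{a,b}\cap\mathcal U)\ \ge\ \dim\mathcal R_{a,b}-\dim\mathcal R_{a+1,b-1}.\tag{3.3}$$

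*3. One dimension is lost at each end.* Let $s$ be the last index of the second block. Take a linked pair $l<k$ in the first block, and vectors $e\in E_l$, $e'\in E_k$ with $\langle e,e'\rangle\ne0$. Let $\eta$ start at $0$, jump by $e$ at $l$, and return to $0$ by jumps in the second block. This is possible because that block is spanning. Let $\theta_j=e'$ for $j<k$ and $\theta_j=0$ for $j\ge k$. Then $\eta\in\mathcal U\cap\mathcal A_s^-$, $\theta\in\mathcal A_s^-$, and
$$\Omega(\eta,\theta)=(\alpha_k-\alpha_l)\langle e,e'\rangle\ne0 .$$
So $\varphi=G\eta\in\mathcal R$ is orthogonal to $\mathcal A_s^+$ but not to $\mathcal A_s^-$. The mirror construction in the last two blocks gives $\psi\in\mathcal R$ orthogonal to $\mathcal A_s^-$ but not to $\mathcal A_s^+$.

Choose the largest $a$ with $\varphi\perp\mathcal A_a^-$ and the smallest $b$ with $\psi\perp\mathcal A_b^+$. Then $a<s<b$, and $\varphi,\psi\in\mathcal R_{a,b}$. The space $\mathcal A_{a+1}^-$ is orthogonal to $\psi$ but not to $\varphi$. The space $\mathcal A_{b-1}^+$ is orthogonal to $\varphi$ but not to $\psi$. Hence $\varphi$ and $\psi$ are linearly independent modulo $\mathcal R_{a+1,b-1}$, and (3.3) gives $\kappa\ge2$. ∎

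The next lemma supplies linked pairs. It is the only place where $\nu\ge3$ is used. The observation that opens its proof is from [Sim(1992), Part II].

**Lemma 3.2.** *Let $W\notin\mathbb RV_0$ be a neutral vector of a non-singular segment, with advances $\alpha_k$. Then every block whose collision graph is connected contains a linked pair.*

**Proof.** Suppose that all advances in the block equal $\alpha$. By (2.1), the vector $W_k-\alpha V_k$ does not change during the block, and its components at the two ends of each edge agree. All its components are then equal, so it is zero in $\mathcal Z$. This contradicts $W\notin\mathbb RV_0$.

By connectedness, the block therefore has two collisions $\sigma_l,\sigma_k$, $l<k$, that share a ball and have different advances. Choose them with $k-l$ minimal. Any other two of $\sigma_l,\dots,\sigma_k$ that share a ball then have equal advances. In particular, no intermediate collision meets both $\sigma_l$ and $\sigma_k$.

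If $\sigma_l=\sigma_k$, these two balls move freely in between, and (2.1) forces $\alpha_l=\alpha_k$. So $\sigma_l=\{i,j\}$ and $\sigma_k=\{j,p\}$ with $i\ne p$. Let $C$ be the component of $i$ in the graph with edges $\sigma_{l+1},\dots,\sigma_{k-1}$. Every edge of $C$ has advance $\alpha_l$, so $C$ contains neither $j$ nor $p$.

Take $u,u'\in\mathbb R^\nu$ with
$$u\perp(v_j-v_i)(t_l+0),\qquad u'\perp(v_j-v_p)(t_k-0).$$
Define $f,f'\in\mathcal Z$ by
$$f_j=u/m_j,\quad f_i=-u/m_i,\qquad f'_j=u'/m_j,\quad f'_p=-u'/m_p,$$
with all other components zero. Then $e=U_l^{-1}f\in E_l$ and $e'=U_{k-1}^{-1}f'\in E_k$. The intermediate reflections keep $f$ supported on $C\cup\{j\}$ and do not change its $j$-th component. Therefore
$$\langle e,e'\rangle=\langle R_{k-1}\cdots R_{l+1}f,\,f'\rangle=\langle u,u'\rangle/m_j.\tag{3.4}$$
Since $\nu\ge3$, we may take $u=u'\ne0$. ∎

Call a non-singular segment *rich* if its collisions can be divided into four consecutive blocks, each of which is spanning and has a connected collision graph.

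**Key Lemma 3.3.** *Let $S^{[0,T]}x$ be rich and non-sufficient. Then the points $x'$ near $x$ with*
$$\dim\mathcal N(S^{[0,T]}x')=\dim\mathcal N(S^{[0,T]}x)\tag{3.5}$$
*lie in a submanifold of codimension two.*

**Proof.** Choose a neutral vector $W\notin\mathbb RV_0$ at $x$. Neutrality is a linear system whose coefficients depend smoothly on $x'$. Select a maximal subsystem that is independent at $x$, and extend $W$ to a smooth solution $W(x')$ of that subsystem. Whenever (3.5) holds, $W(x')$ is neutral.

Regard $V_k$, $W_k=U_kW$ and
$$\alpha_k=\frac{\langle\pi_kW_{k-1},\pi_kV_{k-1}\rangle}{\|\pi_kV_{k-1}\|^2},\qquad A_k=W_{k-1}-\alpha_kV_{k-1}$$
as smooth functions of $x'$. The map $\Psi=(\pi_kA_k)_{k=1}^n$ vanishes wherever (3.5) holds. By the implicit function theorem, it suffices to show that $D\Psi(x)$ has rank at least two.

Let $\delta$ denote differentiation at $x$ along a vector of $\ker D\Psi(x)$, and let $(y,\eta)$ be the corresponding solution of (2.2). We have the identity
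$$W_k-\alpha_kV_k=R_kA_k=A_k-2\langle\mathbf n_k,\pi_kA_k\rangle\mathbf n_k.$$
Since $\pi_kA_k=\pi_k\delta A_k=0$ at $x$, differentiation gives
$$\delta W_{k-1}-\alpha_k\delta V_{k-1}=\delta A_k+(\delta\alpha_k)V_{k-1},$$
$$\delta W_k-\alpha_k\delta V_k=\delta A_k+(\delta\alpha_k)V_k .$$
The first right-hand side is orthogonal to $\mathcal L_k\cap V_{k-1}^\perp$, and $R_k$ maps it to the second. With $z_k=U_k^{-1}\delta W_k$, this says that
$$\zeta_k:=z_{k-1}-\alpha_k\eta_{k-1}=z_k-\alpha_k\eta_k\quad\text{is orthogonal to }E_k .$$
In particular $\zeta_k-\zeta_{k+1}=(\alpha_{k+1}-\alpha_k)\eta_k$. For every $\theta\in\mathcal U$ we obtain
$$\Omega(\eta,\theta)=\sum_{k=1}^{n-1}\langle\zeta_k-\zeta_{k+1},\theta_k\rangle=\sum_{k=1}^n\langle\zeta_k,\Delta\theta_k\rangle=0 .$$
Thus every vector of $\ker D\Psi(x)$ satisfies (3.1). By Lemmas 3.2 and 3.1, this kernel has codimension at least two. ∎

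Let $\mathbf B\subset\widehat{\mathbf M}$ be the set of points whose forward orbit is non-singular and non-sufficient. Nothing is assumed about their past. Let $\mathbf B_1$ consist of those $x\in\mathbf B$ for which every tail $S^{[T,\infty)}x$ has a connected collision graph.

**Corollary 3.4.** *The set $\mathbf B_1$ is covered by countably many submanifolds of codimension two.*

**Proof.** For $x\in\mathbf B_1$, the spaces $\sum_{k\ge a}E_k$ decrease with $a$, so they are constant from some $a_0$ on. Starting at $\sigma_{a_0}$, we can cut off four consecutive finite blocks, each connected and each spanning this limit space. Hence $S^{[T_1,T_2]}x$ is rich and non-sufficient for some rational $0<T_1<T_2$.

Sort the points of $\mathbf B_1$ by $T_1$, $T_2$ and the dimension of the neutral space of this segment. There are countably many classes. By Key Lemma 3.3, pulled back by $S^{T_1}$, each class lies in a submanifold of codimension two near each of its points. Countably many such neighborhoods cover the class. ∎

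## §4. Orbits That Split into Two Groups

If two groups of balls never interact, we can change their relative position $b$ and relative velocity $c$ without affecting their internal motions. We first show that few values of $c$ keep the groups apart. Let $\Lambda=L^{-1}\mathbb Z^\nu$ be the dual lattice.

**Lemma 4.1.** *Let $(q_i(t))_{i\in P}$, $t\ge0$, be a hard ball trajectory, or a branch of one, in $\mathbb T^\nu$ with total momentum zero. Let $\gamma$ be a Lipschitz path in $\mathbb T^\nu$. Denote by $\mathcal C$ the set of $c\in\mathbb R^\nu$ for which some $b$ satisfies*
$$\operatorname{dist}\big(q_i(t)+b+tc,\ \gamma(t)\big)\ge2r\qquad(i\in P,\ t\ge0).\tag{4.1}$$

*(i) The set $\mathcal C$ is covered by countably many affine hyperplanes.*

*(ii) It is covered by countably many affine subspaces of codimension two if the trajectory is non-singular and*
$$\liminf_{T\to\infty}\frac1T\int_0^T\sum_{i\in P}m_i\langle\lambda,v_i(t)\rangle^2\,dt>0\qquad\text{for all }\lambda\in\Lambda\setminus\{0\}.\tag{4.2}$$

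**Proof.** For a bounded measurable function $f$, let $\mathfrak m(f)$ be the limit of $T^{-1}\int_0^Tf\,dt$ along a fixed non-principal ultrafilter on the positive integers. The functions $e^{2\pi\mathrm i\omega t}$, $\omega\in\mathbb R$, are orthonormal for this mean. By Bessel's inequality, each of the sets
$$\Theta_\lambda=\Big\{\omega:\ \mathfrak m\big(e^{2\pi\mathrm i(\langle\lambda,q_i(t)-\gamma(t)\rangle+\omega t)}\big)\ne0\text{ for some }i\in P\Big\}$$
is countable. Call $\lambda\in\Lambda\setminus\{0\}$ *resonant* for $c$ if $\langle\lambda,c\rangle\in\Theta_\lambda$. It suffices to show that every $c\in\mathcal C$ has a resonant vector, and in case (ii) two linearly independent ones.

Fix $b,c$ satisfying (4.1), and put $p_i(t)=q_i(t)+b+tc-\gamma(t)$. The formula $\int f\,d\rho_i=\mathfrak m(f\circ p_i)$, for continuous $f$, defines a probability measure $\rho_i$ on $\mathbb T^\nu$. It vanishes on the open ball of radius $2r$ about $0$, so it is not Haar measure. Its Fourier coefficients vanish at all non-resonant $\lambda\ne0$. Hence a resonant vector exists, which proves (i).

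For (ii), suppose that all resonant vectors are multiples of one primitive $\lambda\in\Lambda$. Each $\rho_i$ is then invariant under the subgroup $\{p:\langle\lambda,p\rangle\in\mathbb Z\}$. So it vanishes on the union of the corresponding translates of the ball, which is the slab
$$\Sigma=\{p:\operatorname{dist}(\langle\lambda,p\rangle,\mathbb Z)<2\varepsilon\},\qquad\varepsilon=r|\lambda| .$$
We show that such an empty slab is incompatible with (4.2).

Choose a smooth $\chi_0:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,3\varepsilon/2]$ and to $1$ on $[2\varepsilon,\infty)$. Put
$$\chi(t)=\prod_{i\in P}\chi_0\big(\operatorname{dist}(\langle\lambda,p_i(t)\rangle,\mathbb Z)\big).$$
Both $1-\chi$ and $|\dot\chi|$ are bounded by sums of continuous functions of the $p_i$ that vanish outside $\Sigma$. Therefore
$$\mathfrak m(1-\chi)=\mathfrak m(|\dot\chi|)=0.\tag{4.3}$$

At times when $\chi>0$, let $h_i\in(\varepsilon,1-\varepsilon)$ be the fractional part of $\langle\lambda,p_i\rangle$. Set
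$$u_i=\langle\lambda,v_i\rangle,\qquad I=\sum_{i\in P}m_ih_iu_i .$$
The difference $\dot h_i-u_i$ does not depend on $i$, and $\sum m_iu_i=0$. Thus $\dot I=\sum m_iu_i^2$ between collisions.

At a collision of $i,j\in P$ we have $q_i-q_j=2r\mathbf n$ modulo the lattice, with $|\mathbf n|=1$. The momenta of $i$ and $j$ change by $\beta\mathbf n$ and $-\beta\mathbf n$, where $\beta>0$. The number $h_i-h_j-2r\langle\lambda,\mathbf n\rangle$ is an integer of absolute value less than $(1-2\varepsilon)+2\varepsilon=1$, so it is zero. The jump of $I$ is therefore
$$\beta\langle\lambda,\mathbf n\rangle(h_i-h_j)=2r\beta\langle\lambda,\mathbf n\rangle^2\ge0 .$$

The function $\chi I$, extended by zero, is bounded, is Lipschitz between collisions, and has non-negative jumps. Integrating its derivative gives
$$\int_0^T\chi\sum m_iu_i^2\,dt\le\text{const}\cdot\Big(1+\int_0^T|\dot\chi|\,dt\Big).$$
By (4.3), $\mathfrak m(\sum m_iu_i^2)=0$. This contradicts (4.2). ∎

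**Proposition 4.2.** *Let $N\ge3$, and divide the balls into two non-empty groups $P,P'$. Let $F_P\subset\widehat{\mathbf M}$ be the set of points whose forward orbit is non-singular and has no collision between the groups. Then $F_P$ is negligible.*

**Proof.** We may assume that $|P|\ge2$. We prove the claim for the closure $F$ of $F_P$ in $\widehat{\mathbf M}$.

*1. The fibers of $F$.* Locally, lift the centers of the balls to $\mathbb R^\nu$. Let $b$ and $c$ be the position and velocity of the center of mass of $P$ relative to that of $P'$. Let $\xi$ list the positions and velocities of the balls relative to the center of mass of their own group. Then $(\xi,(b,c))$ are analytic coordinates. We work in an arbitrarily small product $X\times Y$ of open balls in these coordinates, and write $F_\xi\subset Y$ for the fiber of $F$ over $\xi$.

Each $\xi$ gives initial data for the two groups as isolated systems with zero momentum. Let $D\subset X$ be the set where one of these systems has more than one singularity. By §2.2, $D$ is negligible in $X$.

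Let $X_0\subset X$ be the set where both systems are non-singular and the group $P$ satisfies (4.2). This set has full measure. Indeed, since $|P|\ge2$, each integrand in (4.2) is positive almost everywhere on every positive energy shell of $P$. By Birkhoff's theorem, so is its time average; this does not require ergodicity.

By Galilean invariance, points of $F_P$ satisfy (4.1), with $\gamma$ the path of a fixed ball in the isolated system $P'$. For $\xi\notin D$, passing to a limit shows that every $(b,c)\in F_\xi$ satisfies (4.1) for one of at most four pairs of branches. Lemma 4.1 now gives:

**(a)** If $\xi\notin D$, then $F_\xi$ is a null set.

**(b)** If $\xi\in X_0$, then $F_\xi$ is covered by countably many affine subspaces of codimension two.

*2. The set $F$ is slim.* It is closed, and it is null by (a). By §2.4, it suffices to show that every locally constant function $f$ on $(X\times Y)\setminus F$ is constant.

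For $\xi\in X_0$, the set $Y\setminus F_\xi$ is connected by (b), so $f(\xi,\cdot)$ is constant. For any $\xi\notin D$, the set $Y\setminus F_\xi$ is non-empty by (a). For each $y$ in it, $f(\xi',y)=f(\xi,y)$ for all $\xi'$ near $\xi$. Taking $\xi'$ in the dense set $X_0$ shows that $f(\xi,y)$ does not depend on $y$. Thus $f$ induces a locally constant function on $X\setminus D$. This set is connected and dense in $X$, so $f$ is constant.

*3. The set $F$ is null on hypersurfaces.* Let $J\subset X\times Y$ be a connected analytic hypersurface. The projection $J\to X$ fails to be a submersion exactly where the tangent space of $J$ contains all $Y$-directions. By analyticity, this happens either on a null subset of $J$ or everywhere.

In the first case, near almost every point the slices $J_\xi$ are hypersurfaces of $Y$. By (b), $F_\xi$ is null in $J_\xi$ for almost every $\xi$, and Fubini's theorem applies.

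In the second case, $J$ is locally the product of a hypersurface $J'\subset X$ and an open subset of $Y$. The set $D$ is null in $J'$, so (a) and Fubini's theorem apply. In both cases $F\cap J$ is null in $J$. ∎

## §5. Completing the Proof of Ergodicity

For $N=2$, the relative position of the balls moves in a dispersing billiard, and the masses only affect the time scale. This is the classical case [S-Ch(1987)], [B-Ch-Sz-T(2002)]. Let $N\ge3$.

**The set $\mathbf B$ is negligible.** If $x\in\mathbf B\setminus\mathbf B_1$, then $S^Tx\in F_P$ for some rational $T>0$ and some division into two groups. Moreover, $S^T$ is an analytic diffeomorphism near $x$. The claim follows from Corollary 3.4 and Proposition 4.2.

**The Ansatz holds.** Near almost every one of its points, $\mathcal{SR}^+$ is an analytic manifold to which the direction of free flight is not tangent. This is true at a double collision whose outgoing velocity is transversal to both walls, and at a single tangency with non-zero relative velocity. Near such a point, the map
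$$((q,v),t,s)\mapsto(q+tv,\,sv),\qquad (q,v)\in\mathcal{SR}^+,\quad t>0\text{ small},\quad s>0,$$
parametrizes an analytic hypersurface of $\widehat{\mathbf M}$. If $(q,v)$ violates the requirement of the Ansatz, all its images lie in the negligible set $\mathbf D\cup\mathbf B$. By Fubini's theorem, such points $(q,v)$ form a null set.

**There is only one ergodic component.** Let $-\mathbf B$ be the image of $\mathbf B$ under reversal of velocities, and put
$$\mathbf G=\widehat{\mathbf M}\setminus\big(\mathbf D\cup\mathbf B\cup(-\mathbf B)\big).$$
This is the complement of a slim set in a connected manifold, so it is connected and has full measure. It is invariant under positive scaling of velocities. Hence $\mathbf G\cap\mathbf M$ is connected and has full measure in $\mathbf M$.

The orbit of a point $x\in\mathbf G$ has at most one singularity, so one of its two semi-orbits is non-singular. That semi-orbit is sufficient, because $x\notin\mathbf B\cup(-\mathbf B)$. It belongs to every branch, so $x$ is sufficient.

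By the Theorem on Local Ergodicity, each point of $\mathbf G\cap\mathbf M$ has a neighborhood in a single ergodic component. This component is a locally constant function of the point, hence constant. The flow is therefore ergodic. Almost every point is sufficient, so complete hyperbolicity and the Bernoulli property follow from §2.5. ∎

### Concluding Remark: Hard Disks

A small addition extends the proof to $\nu=2$. In the plane, (3.4) still produces a linked pair unless
$$g:=\langle a,a'\rangle=0,\qquad a=(v_j-v_i)(t_l+0),\quad a'=(v_j-v_p)(t_k-0).$$
We show that two such equations, belonging to disjoint time intervals, have independent differentials. The tool is the familiar form $\mathcal Q=\langle\delta q,\delta V\rangle$, see [L-W(1995)]. By (2.2) it never decreases, and it increases strictly at $\sigma_k$ unless $y_k\perp E_k$.

When $g=0$, take $u=a'$ and $u'=a$ in the proof of Lemma 3.2. Then
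$$dg=\langle f,\delta V_l\rangle+\langle f',\delta V_{k-1}\rangle.$$
Under the invariant symplectic form, $dg$ is dual to $Z=Z_1+Z_2$. Here $Z_1$ and $Z_2$ are the solutions of the linearized flow that equal $(f,0)$ at $t_l+0$ and $(f',0)$ at $t_k-0$, respectively.

Between these times, the supports of $Z_1$ and $Z_2$ share only the ball $j$, where both have $\delta v_j=0$. So $\mathcal Q(Z)=\mathcal Q(Z_1)+\mathcal Q(Z_2)$ on this interval. It follows that $\mathcal Q(Z)\le0$ at $t_l+0$ and $\mathcal Q(Z)\ge0$ at $t_k-0$. At the latter time $\langle\delta q(Z),f'\rangle=\|f'\|^2>0$. Hence $\mathcal Q(Z)>0$ after $t_k$, while $\mathcal Q(Z)\le0$ before $t_l$. Solutions $Z$ belonging to disjoint time intervals therefore cannot be proportional.

Now take two successive rich segments in the proof of Corollary 3.4. Either the proof of Key Lemma 3.3 applies to one of them, or $x$ satisfies two independent equations $g=0$ from a countable list. So Corollary 3.4 holds for $\nu=2$, and §§4–5 apply unchanged.
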